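\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\title{Asynchronous Byzantine Agreement in Near-Optimal Time,\\ via Reweighing and Regret Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how long $n$ players need to reach Byzantine agreement over an asynchronous network, when the adversary sees everything and adaptively corrupts up to $f$ of them. For $f$ linear in $n$, the fastest published protocol, due to King and Saia, has latency $\widetilde O(n^{5/2})$. The best lower bound is $\widetilde\Omega(f^2/n)$, and it holds already for synchronous networks.

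We show that the lower bound is essentially the truth. For every $f\le n/\ln n$ we give a protocol with expected latency $\widetilde O(1+f^2/n)$, which is optimal up to polylogarithmic factors. The protocol is within $n^{o(1)}$ of optimal for every $f=o(n)$. For each $\delta>0$, it tolerates a constant fraction of corruptions with latency $O(n^{1+\delta})$. It never errs and terminates with probability one. Like the protocol of King and Saia, it uses exponential local computation.

The proof reduces agreement to two worst-case online problems that each player solves alone. The first resembles a sample reweighing problem from robust mean estimation, and it identifies players who lie. The second is solved by multiplicative weights, and it identifies players who are not worth waiting for.
\end{abstract}

\section{Introduction}

Reaching a common decision despite faulty participants is the basic task of fault-tolerant computing. In \emph{Byzantine agreement} \cite{LSP82}, each of $n$ players holds a bit and up to $f$ players are corrupted. The others must decide on a common bit, which must be their input if they all had the same one.

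The \emph{asynchronous full-information model} offers the players very little. There are no clocks, no private channels and no cryptography, and the adversary chooses whom to corrupt as it watches the execution. Deterministic agreement is impossible here \cite{FLP85}. Randomized protocols have been known since the 1980s \cite{Ben83,Bra87}, but for $f=\Theta(n)$ their latency is exponential. Polynomial latency was achieved only three decades later \cite{KS16,KS18,HPZ22,HPZ24}.

The polynomial protocols build a shared coin by adding up private coins. The adversary can attack the sum in two ways.
\begin{itemize}
\item \emph{Lies:} corrupted players report coins chosen to cancel the honest ones. The defense is to gather statistical evidence over many shared coins and to blacklist suspects.
\item \emph{Delays:} the adversary holds back the latest coin of up to $f$ players, after seeing it. The defense is to have each player toss about $f^2/n$ coins in sequence, so that $f$ missing coins do not matter.
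\end{itemize}
The costs of the two defenses multiply. For linear $f$, the published upper bounds are all above $n^2$, while the lower bound is about $n$. This leads to:
\begin{quote}
\emph{Question 1: What is the optimal latency of Byzantine agreement in this model? Is it polynomially larger than in a synchronous network?}
\end{quote}

Liars resemble the outliers of robust statistics. Hopkins, Li and Zhang \cite{HLZ20} showed that the removal of outliers can be isolated as a worst-case sample reweighing problem and analyzed by regret minimization. Lateness looks harder to exploit, because the adversary can make any honest player late. We therefore also ask:
\begin{quote}
\emph{Question 2: Can a player learn whom not to wait for, when it cannot tell a silent corrupted player from a slow honest one?}
\end{quote}

\subsection{Our Results}

Our main result answers Question 1, up to lower-order factors, whenever $f=o(n)$.

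\begin{theorem}[Informal, see Theorem~\ref{thm:main}]
Let $f$ be at most a small constant fraction of $n$, and let $\rho=\max\{f/n,\,1/\ln n\}$. Asynchronous Byzantine agreement against an adaptive full-information adversary can be solved with expected latency
\[
\left(1+f^2/n\right)\cdot n^{O(\rho\log(1/\rho))}.
\]
\end{theorem}

Efron \cite{Efr26} proved that every synchronous protocol needs $\widetilde\Omega(f^2/n)$ expected rounds against a rushing adaptive full-information adversary. An asynchronous protocol run in lock step is a synchronous protocol, so the same bound applies to latency. We use it only for the optimality statements below.

\begin{corollary}
The optimal expected latency is $\widetilde\Theta(1+f^2/n)$ for all $f\le n/\ln n$, and $(1+f^2/n)\,n^{o(1)}$ for all $f=o(n)$. For every $\delta>0$ there is $c>0$ such that $cn$ corruptions can be tolerated with expected latency $O(n^{1+\delta})$.
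\end{corollary}

Our presentation parallels that of \cite{HLZ20}. We separate out deterministic meta-problems, solve them by a filter and by a regret bound, and confine probability to checking a promise. For lies, we regard each player as a sample and each shared coin as a new coordinate of that sample.

\begin{theorem}[Informal, see Theorem~\ref{thm:filter}]
A filter estimates the sum of the honest coins online, with error $O(\sqrt{f\log n}+\sqrt n)$ for all but $\widetilde O(f^2/n)$ of the shared coins.
\end{theorem}

For Question 2, the starting point is that an honest player can be late for only one unit of time. So whenever a wait is \emph{expensive}, everyone being waited for is corrupted. A player cannot tell which of its waits were expensive. It does not need to, because a regret bound holds against all explanations at once.

\begin{theorem}[Informal, see Theorem~\ref{thm:cover}]
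A multiplicative weights algorithm maintains a list of $n^3$ sets, each of size at most $f$, with the following property. For every set $B$ of $f$ players, only $O((f/h)\log n)$ of the observed sets of late players lie inside $B$ and have more than $h$ members outside each set on the list.
\end{theorem}

If the late players lie inside a listed set, we discard that whole set. The list is short and is fixed before the coins are tossed, so this introduces little bias. Each of $h$ further late players can hide one coin, and about $h^2/n$ sequential tosses drown these out.

We run such coins in parallel for several tolerances $h_1<h_2<\dots<h_K=f$, and each player uses whichever finishes first. Coin $i$ takes time about $h_i^2/n$. It is waited for at full price only about $f/h_{i-1}$ times. The choice $h_i=\sqrt{fh_{i-1}}$ makes the product $f^2/n$, and it needs only $K=O(\log\log n)$ coins. That is few enough for all of them to come out the same way reasonably often.

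\subsection{Related work}

Ben-Or \cite{Ben83} achieves constant latency for $f=O(\sqrt n)$, and Bracha \cite{Bra87} tolerates $f<n/3$ with exponential latency. King and Saia \cite{KS16,KS18} obtain latency $\widetilde O(n^{5/2})$ for $f<n/400$ with exponential local computation. With polynomial computation they obtain $O(n^3)$ for $f\approx 10^{-9}n$. Huang, Pettie and Zhu \cite{HPZ22,HPZ24} reach $n=(3+\epsilon)f$ with latency $\widetilde O(n^4/\epsilon^8)$ and polynomial computation. We improve the latency, and we do not match their resilience or their local running time. Polylogarithmic latency is known for Monte Carlo protocols against a non-adaptive adversary \cite{KKK10}.

For crash faults, Aspnes \cite{Asp98} and Attiya and Censor \cite{AC08} prove nearly quadratic and quadratic lower bounds on the total number of steps. In synchronous networks, Dufoulon and Pandurangan \cite{DP25} give a protocol with $\widetilde O(1+f^2/n)$ rounds. Efron's bound \cite{Efr26}, which improves on \cite{BB98}, matches it.

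Several of our ingredients are borrowed. The voting loop is Ben-Or's, and shared coins made of many local coins go back to \cite{AH90}. The boards, and the idea that each player blacklists sets with large deviations, come from King and Saia. Boards are read using quorums \cite{ABD95} and an approximate version of the double collect of \cite{AAD93}.

The filter and its invariant originate in \cite{DKK19}. Kane, Diakonikolas, Xiao and Liu \cite{KDXL24} study filters for samples whose coordinates arrive online. Experts that guess the times of a learner's mistakes are due to Ben-David, P\'al and Shalev-Shwartz \cite{BPS09}. To our knowledge, learning from lateness in this way, and combining it with a hierarchy of coins, is new.

\subsection{Organization}

Section~\ref{sec:meta} states and solves the two meta-problems. Section~\ref{sec:protocol} describes the protocol and derives the main theorem from two propositions. These are proved in Sections~\ref{sec:time} and~\ref{sec:success}. Two probabilistic estimates are deferred to Appendix~\ref{sec:app}.

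\section{Preliminaries}

We write $\log$ for the binary logarithm, and $\widetilde O,\widetilde\Omega,\widetilde\Theta$ hide polylogarithmic factors in $n$. For $x\in\mathbb R^n$ and $S\subseteq[n]$, let $x(S)=\sum_{j\in S}x_j$. Bits take values $\pm1$.

\paragraph{The model.}
Players communicate over authenticated point-to-point channels and toss private fair coins. The adversary is computationally unbounded. It sees every state, message and coin as soon as it exists, and it orders all deliveries. At any moment it may corrupt a player, up to $f$ in total. It then controls that player and may discard its undelivered messages.

A player is \emph{good} if it is never corrupted. We write $G$ for the set of good players and $B=[n]\setminus G$. Both sets may depend on the coins. Every message between good players is eventually delivered.

\begin{definition}[latency, as in \cite{HPZ24}]
All players start at time $0$, local computation takes no time, and every message between good players takes at most one unit of time. There is no lower bound on delays, and players have no access to the time. The \emph{latency} of an execution is the time by which all good players have decided and halted.
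\end{definition}

We distinguish \emph{sending} a message to everyone from \emph{broadcasting} it, which refers to the following primitive.

\begin{lemma}[reliable broadcast \cite{Bra87}]
For $f<n/3$ there is a deterministic protocol for broadcasting tagged messages with these properties.
\begin{enumerate}
\item A message broadcast by a good player is accepted by all good players within $O(1)$ time. Good players accept nothing from a good player that it has not broadcast.
\item If a good player accepts a message, then all good players accept it within $O(1)$ time. None accepts a different message with the same sender and tag.
\end{enumerate}
\end{lemma}

We often use that two sets of $n-f$ players have a good player in common.

\section{The Meta-Problems and Their Algorithms}\label{sec:meta}

Both problems in this section are deterministic and involve no communication.

\subsection{Online sample reweighing}

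The promise below counts large deviations instead of summing their squares, in the spirit of the combinatorial centrality of \cite{HLZ20}. The weights we output are $0$ or $1$.

\begin{definition}[online sample reweighing]\label{def:osr}
The problem has parameters $f\ge 1$ and $A,\gamma,\lambda>0$.
\begin{itemize}
\item \emph{Input}: a finite sequence $x_1,x_2,\ldots\in\mathbb R^n$, revealed one vector at a time.
\item \emph{Promise}: there is a set $G$ with $|G|\ge n-f$ such that, for every $S\subseteq G$,
\begin{equation}\label{eq:promise}\tag{$\dagger$}
\#\left\{u:\ |x_u(S)|>A\sqrt{|S|}+\gamma\right\}\le\lambda|S|^2 .
\end{equation}
\item \emph{Output}: after each $x_u$, a set $W_u$ of indices that receive weight zero. The aim is that $x_u([n]\setminus W_u)$ be close to $x_u(G)$.
\end{itemize}
\end{definition}

\begin{theorem}[reweighing via a filter]\label{thm:filter}
Under the promise \eqref{eq:promise}, Algorithm~\ref{alg:filter} satisfies
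\[
\left|x_u([n]\setminus W_u)-x_u(G)\right|\le 24A\sqrt f+2\gamma\log^2(6f)
\]
for all but at most $22\lambda f^2$ values of $u$.
\end{theorem}

Let $b(s)=2A\sqrt s+\gamma(1+\log s)$. Call a nonempty set $S$ \emph{suspicious at step $u$} if $|x_{u'}(S)|>b(|S|)$ for more than $2\lambda|S|^2$ indices $u'\le u$.

\begin{algorithm}[\textsc{Filter}]\label{alg:filter}
Start with $W=\emptyset$. On receiving $x_u$, do the following. While some suspicious set is disjoint from $W$, add a smallest such set to $W$. Then output $W_u=W$.
\end{algorithm}

We first check the usual invariant of a filter. Let $B=[n]\setminus G$.

\begin{lemma}[few good indices are removed]\label{lem:invariant}
At every step, $|W\cap G|\le 3f$.
\end{lemma}

\begin{proof}
It suffices to show that more than a quarter of every added set lies in $B$. Suppose an added set $S$ has size $s$ and $s'=|S\cap B|\le s/4$.

By \eqref{eq:promise}, we have $|x_{u'}(S\cap G)|>A\sqrt s+\gamma$ for at most $\lambda s^2$ indices $u'$. Since $S$ is suspicious, more than $\lambda s^2$ indices $u'\le u$ therefore satisfy
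\[
|x_{u'}(S\cap B)|>b(s)-A\sqrt s-\gamma=A\sqrt s+\gamma\log s .
\]
In particular $S\cap B$ is nonempty. From $1\le s'\le s/4$ we get $b(s')\le A\sqrt s+\gamma\log s$ and $2\lambda s'^2\le\lambda s^2$. So $S\cap B$ is a smaller suspicious set disjoint from $W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filter}]
The error at step $u$ equals $x_u(B\setminus W_u)-x_u(G\cap W_u)$. We make two lists. The first contains the members of $G$ that are ever removed, in order of removal. The second contains $B$ in reverse order of removal, starting with the members that are never removed. Then $G\cap W_u$ and $B\setminus W_u$ are prefixes of these lists, whose lengths are at most $3f$ and $f$.

A \emph{block} is the set of entries of one list in positions $c2^d+1,\dots,(c+1)2^d$, for integers $c,d\ge0$. The binary expansion of its length splits each prefix into blocks of distinct sizes. Call $u$ \emph{exceptional} if some block $I$ in its two splittings has $|x_u(I)|>b(|I|)$. At any other step, each of the two prefixes contributes at most
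\[
\sum_{d:\,2^d\le 3f}b(2^d)\le \frac{2A\sqrt{3f}}{1-2^{-1/2}}+\gamma\log^2(6f)\le 12A\sqrt f+\gamma\log^2(6f).
\]

It remains to count exceptional steps. A block $I\subseteq G$ causes at most $\lambda|I|^2$ of them, by \eqref{eq:promise}. A block $I\subseteq B$ is used only at steps with $I\cap W_u=\emptyset$. It is not suspicious at the last such step, so it causes at most $2\lambda|I|^2$. The total is at most
\[
\sum_{d:\,2^d\le 3f}\frac{3f}{2^d}\,\lambda 4^d+\sum_{d:\,2^d\le f}\frac{f}{2^d}\,2\lambda 4^d\le 18\lambda f^2+4\lambda f^2. \qedhere
\]
\end{proof}

\subsection{Online covering}

Fix a tolerance $h$ with $1\le h\le f$. A set $Z$ \emph{covers} a set $L$ if $|L\setminus Z|\le h$. A list of sets covers $L$ if one of its members does.

\begin{definition}[online covering]
The problem proceeds in at most $H=n^2$ steps.
\begin{itemize}
\item \emph{Output}: before step $u$, a list $\mathcal Z_u$ of $n^3$ subsets of $[n]$, each of size at most $f$.
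\item \emph{Input}: at step $u$, an arbitrary set $L_u\subseteq[n]$ that $\mathcal Z_u$ does not cover.
\end{itemize}
\end{definition}

\begin{theorem}[covering via multiplicative weights]\label{thm:cover}
Algorithm~\ref{alg:cover} guarantees that, for every set $B$ with $|B|\le f$, the number of steps with $L_u\subseteq B$ is $O((f/h)\log n)$.
\end{theorem}

Let $k=\lfloor f/h\rfloor$. An \emph{expert} is a set $J\subseteq[H]$ of at most $k$ steps, so there are at most $(H+1)^k$ experts. The \emph{guess} of $J$ at step $u$ is $\bigcup_{u'\in J,\,u'<u}L_{u'}$ if this union has size at most $f$, and $\emptyset$ otherwise.

\begin{algorithm}[\textsc{Cover}]\label{alg:cover}
Give every expert weight $1$. For $u=1,2,\dots$:
\begin{enumerate}
\item Call $L\subseteq[n]$ \emph{heavy} if the experts whose guesses cover $L$ hold at least a $1/H$ fraction of the total weight.
\item Choose $nH$ guesses one after another, each covering as many as possible of the heavy sets not yet covered. Output them as $\mathcal Z_u$.
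\item On receiving $L_u$, double the weight of every expert whose guess covers $L_u$.
\end{enumerate}
\end{algorithm}

\paragraph{Analysis via regret minimization.}
Let $g_u(J)\in\{0,1\}$ indicate that the guess of $J$ covers $L_u$. Let $\pi_u$ be the vector of normalized weights before step $u$. The following is the standard bound for multiplicative weights \cite{AHK12}.

\begin{lemma}[regret bound]\label{lem:regret}
Every expert $J$ satisfies $\sum_u g_u(J)\le k\log(H+1)+(\log e)\sum_u\langle\pi_u,g_u\rangle$.
\end{lemma}

\begin{proof}
The final weight of $J$ is $2^{\sum_u g_u(J)}$. The final total weight is at most $(H+1)^k\prod_u(1+\langle\pi_u,g_u\rangle)$. Compare the two and take logarithms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By averaging over $\pi_u$, each choice in step 2 covers at least a $1/H$ fraction of the remaining heavy sets. Since $2^n(1-1/H)^{nH}<1$, the list covers all heavy sets. So $L_u$ is not heavy, which means $\langle\pi_u,g_u\rangle<1/H$. By Lemma~\ref{lem:regret}, every expert has total gain at most $k\log(H+1)+2$.

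Now fix $B$, and let $N$ be the number of steps with $L_u\subseteq B$. Go through these steps in order. Put $u$ into $J$ whenever $L_u$ is not covered by the union of the sets $L_{u'}$ with $u'$ already in $J$. This union stays inside $B$ and grows by more than $h$ each time. Hence $|J|\le k$, so $J$ is an expert, and its guess is always this union. It gains at each of the $N$ steps that is not in $J$. Therefore $N\le k+k\log(H+1)+2$.
\end{proof}

\section{Agreement via the Meta-Problems}\label{sec:protocol}

\begin{theorem}[asynchronous Byzantine agreement]\label{thm:main}
There are absolute constants $\rho_0,C>0$ such that the following holds. Let $n\ge 3$, $f\le\rho_0n$ and $\rho=\max\{f/n,1/\ln n\}$. There is a Byzantine agreement protocol that tolerates $f$ adaptive corruptions in the asynchronous full-information model. It always satisfies agreement and validity, and it terminates with probability one. Its expected latency is
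\[
O\!\left(\left(1+f^2/n\right)\cdot n^{C\rho\log(1/\rho)}\right).
\]
Each local step takes $2^{O(n)}$ operations.
\end{theorem}

If $n$ is bounded by a constant, Bracha's protocol suffices. So we assume that $n$ is large and that $\rho_0\le 1/300$ is small, and we make no attempt to optimize constants. Increasing $f$ if necessary, we also assume $f\ge\sqrt n$.

\paragraph{Parameters.}
Set
\[
A=5\sqrt{\ln n},\qquad \gamma=\frac{\sqrt n}{\log^2 n},\qquad \lambda=\frac{4A^2}{\gamma^2},\qquad K=\lceil\log(1/\rho)\rceil\ge2 .
\]
There are $K$ \emph{levels}. Level $i$ has tolerance $h_i$ and length $\ell_i$, where
\[
h_i=f\cdot(\sqrt n/f)^{2^{1-i}}\ \ (i<K),\qquad h_K=f,\qquad \ell_i=\left\lceil 16h_i^2/\gamma^2\right\rceil .
\]
Thus $\sqrt n=h_1\le\dots\le h_K=f$, and $\ell_i=O(h_i^2\log^4n/n)$. Finally, let
\[
q=n^{-C_1\rho\log(1/\rho)},\qquad T=\left\lceil 5000K\lambda f^2/q\right\rceil ,
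\]
where $C_1$ is the absolute constant of Lemma~\ref{lem:lucky}. For small $\rho_0$ and large $n$ we have $q\ge n^{-1/2}$, $T\le n^2$ and $\ell_i\le n^2$.

The protocol runs in \emph{iterations} $t=1,2,\dots$, grouped into \emph{epochs} of $T$ iterations. For each level $i$, every player keeps its own copy of \textsc{Filter} and its own copy of \textsc{Cover} with tolerance $h_i$. It resets them when it starts a new epoch. Their states are never communicated. All messages are tagged with the iteration, the level and any relevant counter.

\paragraph{Boards.}
Each iteration has one \emph{board} per level, and each board has one column per player. To \emph{write} on a board of level $i$, player $j$ does the following for $r=1,\dots,\ell_i$: it tosses a coin, broadcasts it as entry $r$ of column $j$, and waits for $n-f$ acknowledgements of that entry.

A player \emph{records} entry $r$ of a column once it has accepted that entry, with value $\pm1$, and has recorded all earlier entries of the column. It then acknowledges the entry. Its \emph{missing set} for the board is the set of columns that it has not fully recorded. This set starts as $[n]$ and only shrinks.

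To \emph{scan} a board, a player sends a query to everyone. Each recipient replies with the number of entries it has recorded in each column. The scan ends once there are $n-f$ replies such that the scanning player has itself recorded all the entries they claim.

Players record, acknowledge and reply on all boards at all times, whatever iteration they are in. A player that has started writing on a board continues after it leaves that iteration.

\begin{algorithm}[\textsc{Read}, for a board of level $i$ and a list $\mathcal Z$]\leavevmode
\begin{enumerate}
\item Wait until the missing set $L$ is covered, with tolerance $h_i$, by some $Z\in\mathcal Z$. Fix such a $Z$ and let $R=L\setminus Z$.
\item Scan repeatedly, until a scan during which at most $h_i$ new entries are recorded in the columns of $R$.
\item Return $x\in\mathbb R^n$, defined as follows. For $j\in Z$, let $x_j=0$. For $j\notin Z$, let $x_j$ be $\ell_i^{-1/2}$ times the sum of the entries of column $j$ that were recorded when the last scan began.
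\end{enumerate}
\end{algorithm}

\paragraph{The main loop.}
Steps 1 and 2 below form a \emph{gate}. Its purpose is to fix most players' lists, and the value that can be kept, before any coin is tossed. At all times, a player replies \textsf{early} to each vote of iteration $t$ that it receives before it has sent \textsf{go} for iteration $t$.

\begin{algorithm}[iteration $t$ of player $p$]\label{alg:main}
Player $p$ enters with a bit, which for $t=1$ is its input.
\begin{enumerate}
\item For each level $i$, take the current list $\mathcal Z_i$ from \textsc{Cover}. Send the bit to everyone as a \emph{vote}.
\item On receiving $n-f$ \textsf{early} replies, broadcast \textsf{confirm}. On accepting \textsf{confirm} from $n-f$ players, send \textsf{go} to everyone. \emph{Pass the gate} after having sent \textsf{go} and having received \textsf{go} from $n-f$ players and votes from $n-f$ players. Player $p$ is \emph{active} if it has broadcast \textsf{confirm} by this point.
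\item If at least $0.9n$ of the received votes equal $v$, \emph{decide} $v$ (and continue). If at least $0.7n$ of them equal $v$, \emph{keep} $v$.
\item Start writing on all $K$ boards, tossing the first coins at once.
\item If $p$ is not active, it takes $+1$ as its \emph{outcome} and broadcasts \textsf{done}. If $p$ is active, it runs \textsc{Read} with list $\mathcal Z_i$ on every level $i$ in parallel, until one of the following happens.
\begin{enumerate}
\item[(a)] Some level $i$ returns a vector $x$. Then $p$ feeds $x$ to its \textsc{Filter} for level $i$ and obtains a set $W$. It takes the sign of $x([n]\setminus W)$ as its outcome, with ties going to $+1$, and broadcasts \textsf{done}.
\item[(b)] It has accepted \textsf{done} from $0.98n$ players. Then its outcome is $+1$.
\end{enumerate}
\item If $p$ is active, then for each level $i$ it feeds to \textsc{Cover} the last value of its missing set that $\mathcal Z_i$ did not cover. Such a value exists, since $[n]$ is not covered.
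\item \emph{Exit}, and enter iteration $t+1$ with the kept value if there is one, and with the outcome otherwise.
\end{enumerate}
\end{algorithm}

To halt, we add Bracha's standard rule. A player that decides $v$ announces this to everyone. A player that receives $f+1$ announcements of $v$ decides and announces $v$, and one that receives $2f+1$ halts. All good players then halt within $O(1)$ time after all of them decide or one of them halts. It therefore suffices to analyze the protocol without this rule.

\begin{lemma}[voting]\label{lem:vote}
If a good player decides $v$ in iteration $t$, then all good players keep $v$ in that iteration and decide $v$ in the next. If at least $0.96n$ good players vote $v$ in an iteration, then all good players decide $v$ in it. Consequently, agreement and validity always hold.
\end{lemma}

\begin{proof}
A good player misses the votes of at most $f$ players. So if $0.96n$ good players vote $v$, it sees at least $0.96n-f\ge0.9n$ votes for $v$. If a good player decides $v$, then at least $0.9n-f$ good players voted $v$. Every good player then sees at least $0.9n-2f\ge0.7n$ such votes, keeps $v$, and cannot decide $-v$. From then on, all good players vote $v$.
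\end{proof}

Let $\sigma_t$ be the moment just before a player that is not yet corrupted first tosses a coin of iteration $t$. These moments increase with $t$. Let $\sigma^{(k)}$ denote $\sigma_t$ for the first iteration $t$ of epoch $k$. The theorem rests on two propositions.

\begin{proposition}[epochs are short]\label{prop:time}
There is $\Lambda=(f^2/n)\,n^{O(\rho\log(1/\rho))}$ such that, in every execution and for every $k$, all good players finish epoch $k$ by time $k\Lambda$.
\end{proposition}

\begin{proposition}[epochs succeed]\label{prop:success}
Condition on any history up to $\sigma^{(k)}$. With probability at least $1/2$, there is an iteration $t$ in epoch $k$ such that all good players decide in iteration $t+1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Safety is Lemma~\ref{lem:vote}. Let $D_k$ be the event that, at $\sigma^{(k)}$, at least $f+1$ players have decided and are not yet corrupted. It is determined by the history up to $\sigma^{(k)}$.

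At $\sigma^{(k+2)}$, at least $n-2f$ good players have sent \textsf{go} in epoch $k+2$. If epoch $k$ succeeds in the sense of Proposition~\ref{prop:success}, they have all decided. So $D_{k+2}$ has probability at least $1/2$ given any history up to $\sigma^{(k)}$. Hence the probability that none of $D_3,D_5,\dots,D_{2r+1}$ occurs is at most $2^{-r}$.

If $D_k$ occurs, some good player has decided no later than the first iteration of epoch $k$. By Lemma~\ref{lem:vote} and Proposition~\ref{prop:time}, all good players then decide by time $k\Lambda$. The expected latency is therefore $O(\Lambda)$, and termination has probability one.

Finally, \textsc{Filter} and \textsc{Cover} enumerate subsets of $[n]$ and at most $(n^2+1)^{\sqrt n}$ experts, which takes $2^{O(n)}$ operations.
\end{proof}

\section{Time under Delays}\label{sec:time}

This section proves Proposition~\ref{prop:time}. The argument uses no probability. Let $E_t$ be the time by which all good players have entered iteration $t$, so that $E_1=0$.

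\begin{lemma}[basic timing]\label{lem:timing}
In iteration $t$, the following hold.
\begin{enumerate}
\item[(i)] All good players pass the gate by time $E_t+O(1)$.
\item[(ii)] By time $E_t+O(\ell_i)$, the missing set of every good player at level $i$ is a subset of $B$.
\item[(iii)] For a good player, step 2 of \textsc{Read} at level $i$ takes $O(\ell_i)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose no good player has sent \textsf{go} by time $E_t+1$. Then all good players reply \textsf{early} to all good votes, and every good player collects $n-f$ replies. So within $O(1)$ time, either all good players broadcast \textsf{confirm}, or some good player sends \textsf{go}. In both cases, some good player has accepted $n-f$ \textsf{confirm} broadcasts by time $E_t+O(1)$. By reliable broadcast, all good players do so $O(1)$ time later. They all send \textsf{go}, and then they all pass.

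(ii) Each entry of a good column is recorded and acknowledged by all good players within $O(1)$ time.

(iii) A scan takes $O(1)$ time, because entries recorded by one good player are recorded by all within $O(1)$ time. Every scan but the last records more than $h_i$ new entries in the columns of $R$. These columns hold at most $h_i\ell_i$ entries, so there are at most $\ell_i$ scans.
\end{proof}

Say that a good player is \emph{stuck at level $i$} in iteration $t$ if it has not exited by time $E_t+C_2\ell_i$. Here $C_2$ is a constant larger than the sum of the constants in Lemma~\ref{lem:timing}.

\begin{lemma}[expensive waits are rare]\label{lem:stuck}
No good player is ever stuck at level $K$. For $i<K$, each good player is stuck at level $i$ in $O((f/h_i)\log n)$ iterations of each epoch.
\end{lemma}

\begin{proof}
Let $p$ be stuck at level $i$. Then $p$ is active, since inactive players exit on passing the gate. Let $L\subseteq B$ be its missing set at a time, given by Lemma~\ref{lem:timing}(i) and (ii), when it has also passed the gate. If $\mathcal Z_i$ covered $L$, then \textsc{Read} would return in time, by part (iii). So $\mathcal Z_i$ does not cover $L$.

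This is impossible for $i=K$, because $|L|\le f=h_K$. For $i<K$, the set that $p$ feeds to \textsc{Cover} is $L$ or a later value of the missing set. Either way it is a subset of $B$. Theorem~\ref{thm:cover} bounds the number of such iterations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
For iteration $t$, let $i(t)$ be the least level at which fewer than $n/100$ good players are stuck. By time $E_t+C_2\ell_{i(t)}$, at least $n-f-n/100\ge0.98n$ good players have exited. Either all of them broadcast \textsf{done}, or one of them accepted $0.98n$ \textsf{done} broadcasts. In both cases, every good player exits within $O(1)$ further time. So $E_{t+1}-E_t=O(\ell_{i(t)})$.

If $i(t)=i\ge2$, then at least $n/100$ good players are stuck at level $i-1$. Summing Lemma~\ref{lem:stuck} over the good players shows that this happens in $O((f/h_{i-1})\log n)$ iterations of an epoch. The increments $E_{t+1}-E_t$ of an epoch therefore sum to
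\[
O\Big(T\ell_1+\log n\sum_{i=2}^K\frac{f\,\ell_i}{h_{i-1}}\Big)
=O\Big(T\log^4n+\frac{f\log^5n}{n}\sum_{i=2}^K\frac{h_i^2}{h_{i-1}}\Big).
\]
For $i<K$ we have $h_i^2/h_{i-1}=f$. For $i=K$ the ratio is $f(f/\sqrt n)^{2^{2-K}}\le fn^{2\rho}$. Also $T=O(K(f^2/n)\log^5n/q)$. Finally, $\rho\ge1/\ln n$ gives $n^{\rho\log(1/\rho)}\ge\ln n$, so the logarithmic factors are absorbed into $n^{O(\rho\log(1/\rho))}$.
\end{proof}

\section{Agreement under Corruptions}\label{sec:success}

We now prove Proposition~\ref{prop:success}. Fix an epoch $k$ and condition on the history up to $\sigma^{(k)}$. All iterations below belong to this epoch.

Define the \emph{target} $v_t$ as the majority of the votes of iteration $t$ sent before $\sigma_t$ by players that are not yet corrupted at $\sigma_t$. Ties go to $+1$.

\begin{lemma}[the gate]\label{lem:gate}
In iteration $t$, the following hold.
\begin{enumerate}
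\item[(i)] Every active good player fixed its lists before $\sigma_t$.
\item[(ii)] A good player can keep only the value $v_t$.
\item[(iii)] At least $0.98n-3f$ good players obtain their outcome by rule 5(a).
\end{enumerate}
\end{lemma}

\begin{proof}
By $\sigma_t$, some player has received \textsf{go} from $n-f$ players.

(i) An active good player $p$ has $n-f$ \textsf{early} replies. Some good player belongs to both sets of $n-f$. It received the vote of $p$ before it sent \textsf{go}, and hence before $\sigma_t$. The lists of $p$ were fixed before that vote.

(ii) If a good player keeps $v$, then at least $0.7n-f$ good players vote $v$. At least $n-2f$ good players sent \textsf{go}, and so voted, before $\sigma_t$. Hence at least $0.7n-3f>n/2$ good players voted $v$ before $\sigma_t$.

(iii) The first good player to send \textsf{go} has accepted $n-f$ \textsf{confirm} broadcasts, and no good player has passed the gate yet. So at most $2f$ good players are inactive. Moreover, at least $0.98n-f$ good players broadcast \textsf{done}. This is immediate if some good player uses rule 5(b), and otherwise all good players broadcast it. The active ones among them used rule 5(a).
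\end{proof}

\paragraph{The honest coins.}
Call a toss \emph{honest} if the player is not yet corrupted when it makes it. For each board $(t,i)$, draw independent uniform signs $\xi_{t,i,1},\dots,\xi_{t,i,n\ell_i}$. Let the $r$th honest toss on that board have the value $v_t\,\xi_{t,i,r}$, and keep the unused signs hidden. Since $v_t$ is determined at $\sigma_t$, the execution has the correct distribution.

For $S\subseteq[n]$ and $0\le\tau\le n\ell_i$, consider the first $\tau$ honest tosses on board $(t,i)$, or all of them if there are fewer. Let $Y_{t,i}(S,\tau)$ be $\ell_i^{-1/2}$ times the sum of those made by players in $S$.

For $a\in[n^3]$, let $Z_{p,t,i,a}$ be the $a$th set on the list of player $p$ for board $(t,i)$, provided that $p$ fixed this list before $\sigma_t$ while uncorrupted. Otherwise let $Z_{p,t,i,a}=\emptyset$. These sets are determined at $\sigma_t$.

The next two lemmas are proved in Appendix~\ref{sec:app}. The first holds for all sets $S$ at once, which is what allows $B$ to be chosen adaptively.

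\begin{lemma}[deterministic conditions]\label{lem:conc}
With probability at least $1-2/n$, the following hold for all players $p$ and levels $i$.
\begin{enumerate}
\ite[(i)] For all $t,a,\tau$, we have $|Y_{t,i}(Z_{p,t,i,a},\tau)|\le A\sqrt f$.
\item[(ii)] For every $S\subseteq[n]$, there are at most $\lambda|S|^2$ iterations $t$ for which some $a,\tau$ satisfy
\[
|Y_{t,i}(S\setminus Z_{p,t,i,a},\tau)|>A\sqrt{|S|}+\gamma/2 .
\]
\end{enumerate}
\end{lemma}

Let $z=26A\sqrt f+4\sqrt n$. Call iteration $t$ \emph{lucky} if
\[
\sum_{r\le\tau}\xi_{t,i,r}\ge z\sqrt{\ell_i}\qquad\text{for every level $i$ and every $\tau\in[n\ell_i/2,\,n\ell_i]$.}
\]
Luck depends only on the hidden signs, so it is independent across iterations.

\begin{lemma}[luck]\label{lem:lucky}
There is an absolute constant $C_1$ such that each iteration is lucky with probability at least $q=n^{-C_1\rho\log(1/\rho)}$.
\end{lemma}

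We next relate what a player reads to the honest coins.

\begin{lemma}[reading a board]\label{lem:read}
Suppose \textsc{Read} returns $x$ to a good player on board $(t,i)$, using the set $Z$. Let $\tau$ be the number of honest tosses made on the board when the last scan began. Then $\tau\ge n\ell_i/2$, and for every $S\subseteq G$,
\[
\left|x(S)-Y_{t,i}(S\setminus Z,\tau)\right|\le\gamma/2 .
\]
\end{lemma}

\begin{proof}
The covered set $L$ has size at most $f+h_i\le 2f$. So at least $n-3f\ge n/2$ good columns are complete, which gives the bound on $\tau$.

A good column outside $Z\cup R$ is fully recorded and contributes no error. Consider a good $j\in R$ that had tossed $r\ge2$ coins when the last scan began. It already had $n-f$ acknowledgements of entry $r-1$. One of them came from a good player whose reply is used in the scan, and that reply claims at least $r-1$ entries of column $j$. So the reader has recorded at least $r-1$ of them when the scan ends. For $r\le1$ this is trivially true.

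At most $h_i$ entries of the columns in $R$ are recorded during the last scan. So when it began, at most $h_i+|R|\le2h_i$ coins tossed by good players outside $Z$ were unrecorded. Every recorded entry of a good column is a coin that its owner tossed. The difference is thus at most $2h_i/\sqrt{\ell_i}\le\gamma/2$.
\end{proof}

\begin{lemma}[a good player is rarely misled]\label{lem:misled}
Assume the conditions of Lemma~\ref{lem:conc}, and let $p$ be good. There are at most $23K\lambda f^2$ lucky iterations $t$ in which $p$ uses rule 5(a) and obtains an outcome other than $v_t$.
\end{lemma}

\begin{proof}
Fix a level $i$, and consider the iterations in which $p$ uses rule 5(a) with this level. By Lemma~\ref{lem:gate}(i), the set $Z$ that $p$ uses is one of the sets $Z_{p,t,i,a}$.

\emph{Promise.} By Lemma~\ref{lem:read} and Lemma~\ref{lem:conc}(ii), the vectors that $p$ feeds to this copy of \textsc{Filter} satisfy \eqref{eq:promise}.

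\emph{Output.} Since $6f\le n$, we have $2\gamma\log^2(6f)\le2\sqrt n$. By Theorem~\ref{thm:filter}, in all but $22\lambda f^2$ of these iterations,
\[
|x([n]\setminus W)-x(G)|\le24A\sqrt f+2\sqrt n .
\]
Write $Y(S)$ for $Y_{t,i}(S,\tau)$, with $\tau$ as in Lemma~\ref{lem:read}. That lemma gives $|x(G)-Y(G\setminus Z)|\le\gamma/2$. Moreover,
\[
Y(G\setminus Z)=Y([n])-Y(Z)-Y(B\setminus Z).
\]
By Lemma~\ref{lem:conc}(i), $|Y(Z)|\le A\sqrt f$. By part (ii) with $S=B$, we have $|Y(B\setminus Z)|\le A\sqrt f+\gamma/2$ in all but $\lambda f^2$ iterations. So outside at most $23\lambda f^2$ iterations,
\[
|x([n]\setminus W)-Y([n])|\le26A\sqrt f+2\sqrt n+\gamma<z .
\]
In a lucky iteration $v_tY([n])\ge z$, because $\tau\ge n\ell_i/2$. The outcome is then $v_t$. Summing over the $K$ levels completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:success}]
We have $qT\ge5000K\lambda f^2\ge5000$. By Lemma~\ref{lem:lucky} and a Chernoff bound, with probability at least $0.9$ there are at least $qT/2\ge2500K\lambda f^2$ lucky iterations. With probability at least $1/2$, this event and the conditions of Lemma~\ref{lem:conc} both hold. Assume that they do.

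Summing Lemma~\ref{lem:misled} over the good players shows that, in some lucky iteration $t$, at most $23n/2500<n/100$ good players are misled. By Lemma~\ref{lem:gate}(iii), at least $0.97n-3f\ge0.96n$ good players obtain the outcome $v_t$. By Lemma~\ref{lem:gate}(ii), they vote $v_t$ in iteration $t+1$, whether or not they keep a value. By Lemma~\ref{lem:vote}, all good players decide in that iteration.
\end{proof}

\section{Discussion}

For $f\le n/\ln n$, asynchrony costs only a polylogarithmic factor in the latency of Byzantine agreement. The reason is that both of the adversary's tools leave evidence. Lies are limited by reweighing, and delays that consume real time are limited by a regret bound.

Our result does not settle the following cases.
\begin{itemize}
\item For $f=\rho n$ with constant $\rho$, our exponent $1+O(\rho\log(1/\rho))$ approaches $1$ only as $\rho\to0$, and we obtain nothing near $f=n/3$. The loss comes from union bounds, notably over which listed set is discarded. We do not know whether it is necessary.
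\item Our local computation is exponential. A polynomial-time protocol of the same latency would follow from efficient solutions to the two meta-problems.
\item We bound time, and not the length of chains of messages. An adversary that delivers some messages very quickly can make the players work through the longest board in every iteration. It gains no time by doing so.
\end{itemize}

\appendix
\section{Technical Lemmas and Proofs}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:conc}}

List all honest tosses of the epoch in the order in which they occur. Given the past, each is a uniform sign. Suppose we multiply each toss by a coefficient that is determined before it, and that the squared coefficients always sum to at most $V$. By the Azuma--Hoeffding inequality, the resulting sum exceeds $y$ with probability at most $e^{-y^2/(2V)}$.

This applies to signed sums of the quantities in the lemma, even when the boards overlap in time. Indeed, $Z_{p,t,i,a}$ is determined before the first honest toss of iteration $t$, and the position of a toss on its board is known before it is made. There are at most $n^2$ pairs $(p,i)$. There are at most $n^2\cdot n^3\cdot(n^3+1)\cdot2\le n^9$ choices of $t,a,\tau$ and a sign.

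For (i), at most $f\ell_i$ coefficients are nonzero, and each equals $\pm\ell_i^{-1/2}$. So $V=f$, and each choice fails with probability at most $e^{-A^2/2}=n^{-12.5}$. The total is at most $n^{-1.5}$.

For (ii), the empty set is trivial. Fix $S$ of size $s\ge1$, and let $m=\lfloor\lambda s^2\rfloor+1$, so that $\gamma\sqrt m/2\ge As$. If (ii) fails for $S$, then there are $m$ distinct iterations, each with a choice of $a$, $\tau$ and a sign, whose signed sum exceeds
\[
m\left(A\sqrt s+\gamma/2\right)\ge A\left(m\sqrt s+s\sqrt m\right).
\]
For fixed choices, $V=ms$. So this has probability at most
\[
\exp\left(-\frac{A^2(m^2s+s^2m)}{2ms}\right)=n^{-12.5(m+s)}.
\]
For a given $s$ there are at most $n^2\cdot n^s\cdot n^{9m}$ choices, which together contribute at most $n^{-12}$. Summing over $s\le n$ proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:lucky}}

We use a standard consequence of Stirling's formula. There is an absolute constant $c$ such that, for large $m$ and $\sqrt m\le y\le m/2$, a sum of $m$ independent uniform signs is at least $y$ with probability at least $e^{-cy^2/m}$.

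Fix a level $i$. Let $N=n\ell_i$, $m=\lceil N/2\rceil$ and $y=z\sqrt{\ell_i}+2\sqrt N$. Since $z=O(\sqrt{n\ln n})$, we have $\sqrt m\le y\le m/2$ for large $n$. Moreover,
\[
y^2/m=O\!\left(1+z^2/n\right)=O\!\left(1+(f/n)\ln n\right)=O(\rho\ln n).
\]
So the first $m$ signs sum to at least $y$ with probability at least $n^{-O(\rho)}$. By Kolmogorov's inequality, with probability at least $3/4$ every partial sum of the remaining signs is at least $-2\sqrt N$. The two events are independent, and together they imply the condition of luck at level $i$.

Since $\rho\ln n\ge1$, the factor $3/4$ is absorbed into $n^{-O(\rho)}$. The $K\le2\log(1/\rho)$ levels are independent, so the iteration is lucky with probability at least $n^{-O(\rho\log(1/\rho))}$. The implied constant does not depend on $T$. \qed

\end{document}
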